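\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\C{{\mathbb C}}
\def\P{{\mathbb P}}\def\A{{\mathbb A}}\def\G{{\mathbb G}}
\def\O{{\mathcal O}}\def\M{{\mathcal M}}\def\N{{\mathcal N}}
\def\Res{{\rm Res}}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\title{\uppercase{Finiteness of integral points through covers which split the divisor at infinity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

This article presents a method for proving that the integral points on a variety of arbitrary dimension are finite in number, or are not Zariski dense. The main hypothesis concerns the fundamental group near the divisor at infinity. We deduce the Lang--Vojta conjecture for affine varieties with a proper period map, and finiteness theorems of Shafarevich type for families of any dimension and any Hodge level.

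Two limitations should be stated at the outset. The proofs use Schmidt's Subspace Theorem, so they give no bound for heights. And the Shafarevich conjecture for hypersurfaces is not obtained in full: we prove it away from an explicit locus in the boundary of the moduli space.

\medskip

Our starting point is the paper \cite{CZ3} of Corvaja and Zannier, continued in \cite{CLZ}. There an unramified cover of a curve of genus $2$ replaces one point at infinity by three, and this yields effectivity for a dense set of curves. Effectivity for all curves has since been announced (see the discussion in \cite{Me}). In higher dimension it is finiteness itself which is missing.

Splitting the points at infinity is also the first step in the proof of Siegel's theorem in \cite{CZ1}. It does not generalize directly, because in dimension $\ge2$ an ample divisor stays connected in every cover. Faltings \cite{Fa}, Zannier \cite{Za}, Levin \cite{Le} and Achenjang--Morrow \cite{AM} treat special divisors which break, in a suitable cover, into many big components. We go in the opposite direction. We resolve the divisor at infinity and break one component at a time into many {\it disjoint} pieces, none of which need be big.

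The estimates are of the kind introduced in \cite{CZ1}, \cite{CZ2} and developed by Ru--Vojta \cite{RV}. The gain coming from covers was used by McKinnon--Roth \cite{MR} for approximation to a point, and in \cite{ELV}, \cite{BM}, \cite{Ch} to show that integral points are sparse. Finiteness for many irreducible divisors is derived in \cite{CGMP} from moduli of curves.

\medskip

Varieties are over $\overline\Q\subset\C$. Let $\tilde X$ be smooth, projective and irreducible of dimension $n\ge1$, let $D$ be a simple normal crossing divisor, and put $X=\tilde X-D$. Let $k$ be a number field of definition and $S$ a finite set of places containing the archimedean ones. We normalize Weil functions $\lambda_{E,v}$ so that the proximity
$$m_S(P,E)=\sum_{v\in S}\lambda_{E,v}(P)$$
is invariant under extension of $k$. A subset of $X(k)$ is {\it $S$-integral} if on it $\lambda_{D,v}\le c_v$ for all $v\notin S$, with constants $c_v$ almost all zero. On an affine variety this means that the coordinates have bounded denominators outside $S$. A variety {\it has finitely many integral points} if all such sets are finite, for all $k$ and $S$.

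Call a component $E$ of $D$ {\it splittable} if, for every $r$, there is a connected Galois \'etale cover of $X$ such that the normalization of $\tilde X$ in it has at least $r$ irreducible components above $E$.

\begin{theorem}\label{T.main}
Let $E$ be splittable, $A$ an ample divisor and $\epsilon>0$. There is a proper closed subset $Z\subset\tilde X$, independent of $k$ and $S$, such that in every $S$-integral set all but finitely many points $P\notin Z$ satisfy
$$m_S(P,E)\le\epsilon\, h_A(P).$$
If some effective combination of splittable components is big, then there is a proper closed subset of $X$ outside which every $S$-integral set is finite, over every number field.
\end{theorem}

The hypothesis can be checked by monodromy, and this gives three finiteness theorems.

\begin{theorem}\label{T.vhs}
A smooth affine variety carrying a polarized variation of $\Z$-Hodge structure with proper period map has finitely many integral points.
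\end{theorem}

\begin{theorem}\label{T.fam}
Let $\mathcal Y\to B$ be a flat projective family over a projective variety, with connected fibres of dimension $\ge2$. Suppose that each singular fibre has only isolated log canonical hypersurface singularities, and has a globally generated dualizing sheaf. If the open set of $B$ parametrizing smooth fibres is affine, then it has finitely many integral points.
\end{theorem}

For hypersurfaces much worse degenerations can be allowed. Let $V$ be the space of forms of degree $d\ge3$ in $m\ge2$ variables, and $\Delta$ the discriminant. A form $F$ has {\it good reduction outside $S$} if its coefficients lie in $\O_S$ and $\Delta(F)\in\O_S^*$. The Shafarevich conjecture for hypersurfaces \cite{JL} predicts that these forms lie in finitely many $GL_m$-orbits. It is known for Hodge level $\le1$ and in a few other cases (see \cite{JL}). Lawrence--Venkatesh \cite{LV} proved that these forms are not Zariski dense in $V$ when $m$ and $d$ are large. Lawrence--Sawin \cite{LS} proved finiteness for hypersurfaces in abelian varieties.

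For any nonzero $F$, the variety $M_F=\{F=1\}\subset\A^m$ is smooth and carries the volume form $\omega=dx_1\cdots dx_m/dF$. Call $F$ {\it periodless} if $\omega$ is exact on $M_F$. Let $\overline\M=\P(V)/\!/SL_m$, and let $\N\subset\overline\M$ be the Zariski closure of the set of classes of semistable periodless forms. Exactness can be tested with algebraic forms, so $\N$ is defined over $\Q$.

\begin{theorem}\label{T.hyp}
{\rm(a)} If a closed subvariety $B\subset\P(V)$ contains no periodless form, then $B-\{\Delta=0\}$ has finitely many integral points.

{\rm(b)} Let $F_1,F_2,\ldots$ be forms with good reduction outside $S$, pairwise inequivalent under $GL_m(\overline\Q)$. Then, for some $v\in S$, their classes in $\overline\M(k_v)$ have a point of accumulation in $\N$.
\end{theorem}

NOTE: (i) A periodless form has log canonical threshold $<m/d$, and hence a point of multiplicity $>d/m$ (Proposition \ref{P.lct}). So an infinite sequence as in (b) must degenerate, at some place of $S$, to a semistable hypersurface with singularities of this size. The same threshold governs the extension of the period map in Park's work \cite{Pa}.

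(ii) Theorems \ref{T.vhs}, \ref{T.fam} and \ref{T.hyp} give finiteness, not only non-density. They assume nothing about the size of the monodromy group or about the Hodge numbers, and they hold over every number field.

\subsection{Some explicit examples}

CURVES AND TORI. Every point at infinity of a hyperbolic affine curve is splittable, so for $n=1$ Theorem \ref{T.main} is Siegel's theorem, with essentially the proof of \cite{CZ1}. No boundary component of a toric compactification of $\G_m^n$ is splittable, in accordance with the density of integral points.

\medskip

IRREDUCIBLE PLANE CURVES. Let $Y$ be any smooth projective variety of dimension $\ge3$, and take a general net in a sufficiently ample linear system on $Y$. Its singular members have only singularities of types $A_1$ and $A_2$, and they are parametrized by an irreducible plane curve. By Theorem \ref{T.fam}, the complement of this curve in $\P^2$ has finitely many integral points.

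\medskip

LARGE LINEAR SYSTEMS. The forms with a point of multiplicity $>d/m$ make up a closed set of codimension at least
$$c(m,d)=\binom{\lfloor d/m\rfloor+m-1}{m-1}-(m-1).$$
By Theorem \ref{T.hyp}(a), a general linear system of dimension $<c(m,d)$ has only finitely many members with good reduction outside $S$. For fixed $m$ and large $d$, the number $c(m,d)$ is a positive proportion of $\dim V$.

\medskip

HEISENBERG SYMMETRY. Let $m=p$ be prime and $\zeta$ a primitive $p$-th root of unity. Consider the group generated by $x_i\mapsto x_{i+1}$ and $x_i\mapsto\zeta^ix_i$, for $i\in\Z/p$. {\it In each degree $d\ge3$, only finitely many hypersurfaces invariant under this group have good reduction outside $S$.} For $p=d=5$ this covers a five-dimensional family of quintic threefolds through the Fermat quintic.

The invariant hypersurfaces form finitely many linear systems, so it suffices to see that each of them has threshold $\ge p/d$. This is due to Cheltsov--Shramov \cite{CS}, and the proof is short. If it failed, the multiplier ideal for some exponent $<p/d$ would define a nonempty invariant subscheme $\Sigma\ne\P^{p-1}$. By Nadel's vanishing theorem its Hilbert polynomial satisfies $\chi(j)=h^0(\O_\Sigma(j))$ for $j\ge0$, and $\chi(0)=1$. For $0<j<p$ the centre of the group acts on $H^0(\O_\Sigma(j))$ by a nontrivial character, so $p\mid\chi(j)$. But $\deg\chi\le p-2$ gives $\sum_{j=0}^{p-1}(-1)^j\binom{p-1}j\chi(j)=0$, which is impossible modulo $p$.

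\section{Our method - Splitting one component at a time}

The arithmetic input is Vojta's form of Schmidt's theorem (\cite{Vo}; see also \cite{Le}).

\medskip

{\bf Subspace Theorem}: {\it Let $H_1,\ldots,H_s$ be hyperplanes in $\P^{\ell-1}$ over $\overline\Q$. There is a finite union of hyperplanes $Z_0$ such that, for every $k$ and $S$, all but finitely many $Q\in\P^{\ell-1}(k)-Z_0$ satisfy
$$\sum_{v\in S}\max_I\sum_{i\in I}\lambda_{H_i,v}(Q)\le(\ell+1)h(Q).$$
Here $I$ runs over the sets of indices for which the equations of the $H_i$ are linearly independent.}

\medskip

Let $\pi:Y\to\tilde X$ be the normalization in a connected Galois \'etale cover of $X$, with $r$ irreducible components above $E$. Replace $A$ by a multiple so that $A$ and $A+E$ are very ample. Two features of this situation are used.

\medskip

{\bf A}. {\it We have $\pi^*E=E_1+\cdots+E_r$, where the $E_i$ are effective Cartier divisors with disjoint supports, permuted transitively by the Galois group.}

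\smallskip

Near a point of $E$ choose coordinates with $D=\{z_1\cdots z_a=0\}$ and $E=\{z_1=0\}$. Each local component of $Y$ is a quotient of a polydisc $z_j=w_j^e$ ($j\le a$) by a finite group. The preimage of $E$ in it is the image of $\{w_1=0\}$, which is irreducible. So $\pi^{-1}(E)$ is locally irreducible, and its irreducible components are disjoint. The Cartier divisor $\pi^*E$ decomposes accordingly.

\medskip

{\bf B}. {\it Let $\tau$ be a positive integer, and suppose that
\begin{equation}\label{E.r}
r>2n\,\tau(\tau+1)^{n-1}\,(A^{n-1}\cdot E)/A^n .
\end{equation}
Put $L=N\pi^*A$. For all large $N$ and every $i$, we have $h^0(L-\tau NE_i)\ge\frac12h^0(L)$.}

\smallskip

By {\bf A}, the scheme $\tau N\pi^*E$ is the disjoint union of $r$ conjugate schemes $\tau NE_i$. Hence
$$h^0(L)-h^0(L-\tau NE_i)\le\frac1r\,h^0(\tau N\pi^*E,\,L)\le\frac1r\sum_{j<\tau N}h^0\big(\pi^*E,\ \pi^*(NA-jE)\big).$$
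As $Y$ is normal, $\pi^*E$ has no embedded components. Sections of $A$ and $A+E$ which do not vanish identically on $E$ therefore pull back to non-zero-divisors on $\pi^*E$. Multiplying by their powers, we see that each term of the sum is at most
$$h^0\big(\pi^*E,\ (\tau+1)N\pi^*A\big)\sim\deg\pi\cdot(A^{n-1}\cdot E)\,\frac{((\tau+1)N)^{n-1}}{(n-1)!}.$$
Since $h^0(L)\sim\deg\pi\cdot A^nN^n/n!$, the claim follows from \eqref{E.r}.

\medskip

NOTE: The degree of $\pi$ has cancelled, so the bound \eqref{E.r} depends only on $\tilde X$, $A$, $E$ and $\tau$.

\subsection{Proof of Theorem \ref{T.main}}\label{SS.main}

Choose $\tau>4/\epsilon$, then a cover satisfying \eqref{E.r}, then $N$ so large that {\bf B} holds and $L$ is very ample. Embed $Y$ in $\P^{\ell-1}$ by $L$, where $\ell=h^0(L)$. For each $i$ choose a basis $s_{i1},\ldots,s_{i\ell}$ of $H^0(Y,L)$, at least half of whose elements vanish on $\tau NE_i$. At each place $v$ we then have
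$$\sum_j\lambda_{s_{ij},v}\ \ge\ \frac{\ell\tau N}2\,\lambda_{E_i,v}+O(1).$$
Since the $E_i$ are disjoint, we also have $\lambda_{E,v}\circ\pi=\max_i\lambda_{E_i,v}+O(1)$.

Let $P$ run through an $S$-integral set. By the Chevalley--Weil theorem the points $Q\in\pi^{-1}(P)$ are all defined over one number field. We may call it $k$, replacing $S$ by the set of places above it. Apply the Subspace Theorem to the hyperplanes $s_{ij}=0$, and put $Z=\pi(Y\cap Z_0)$. This is a proper closed subset, independent of $k$ and $S$. For all but finitely many $P\notin Z$ we get
$$\frac{\ell\tau N}2\,m_S(P,E)\le(\ell+1)N\,h_A(P)+O(1).$$
Thus $m_S(P,E)\le(4/\tau)h_A(P)+O(1)$, and Northcott's theorem gives the first assertion.

Now let $D'$ be a big effective combination of components of $D$. There is $a>0$ with $h_A\le a\,h_{D'}+O(1)$ outside a proper closed subset. On an $S$-integral set $h_{D'}=m_S(\cdot,D')+O(1)$. If all the components of $D'$ are splittable, the first assertion with small $\epsilon$ shows that $h_A$ is bounded on the part of the set lying outside a fixed proper closed subset. This gives the second assertion. \qed

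\medskip

We shall apply the theorem in the following form.

\begin{lemma}\label{L.dev}
Let $U$ be an affine open subset of a projective variety $\overline U$, and let $\Sigma$ be an infinite $S$-integral subset of $U$. After enlarging $k$, there are a pair $(\tilde X,D)$, a morphism $\tilde X\to\overline U$ under which $X$ is the preimage of $U$, and a component $E$ of $D$ such that:

{\rm(i)} $E$ is not splittable;

{\rm(ii)} $m_S(\cdot,E)$ is unbounded on the set of points of $X(k)$ lying over $\Sigma$.
\end{lemma}

\begin{proof}
Take an irreducible component of positive dimension of the Zariski closure of $\Sigma$ in $\overline U$. Let $\tilde X$ be a resolution of it such that the preimage $D$ of $\overline U-U$ is a simple normal crossing divisor, and such that a closed embedding $U\subset\A^N$ extends to a morphism $\tilde X\to\P^N$. Since $X\to\A^N$ is proper, the pull-back $D'$ of the hyperplane at infinity has support $D$, and it is big. The points of $X(k)$ over $\Sigma$ form a Zariski dense $S$-integral set. If each component of $D$ were splittable or had bounded proximity on this set, the last paragraph of the preceding proof would show that the set is not dense.
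\end{proof}

\subsection{Monodromy, and the proof of Theorem \ref{T.vhs}}

Let $W$ be a smooth irreducible complex variety, $W^\circ$ a dense Zariski open subset, and $E$ an irreducible divisor contained in $W-W^\circ$. Take a tubular neighbourhood $\mathcal T$ of a sufficiently small dense Zariski open subset of $E$. The {\it local group} $H_E$ is the image of $\pi_1(\mathcal T-E)$ in $\pi_1(W^\circ)$. It is well defined up to conjugacy, and the meridian $\gamma_E$ is central in it.

Let $\rho$ be a homomorphism from $\pi_1(W^\circ)$ to a complex linear algebraic group. Write $G$ for the Zariski closure of its image and $G^\circ$ for the identity component. We say that $\rho$ {\it drops at $E$} if the Zariski closure of $\rho(H_E)$ does not contain $G^\circ$, that is, has smaller dimension than $G$.

\begin{lemma}\label{L.drop}
{\rm(i)} If a representation of $\pi_1(X)$ drops at a component $E$ of $D$, then $E$ is splittable.

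{\rm(ii)} If $G^\circ$ is semisimple and $\rho$ does not drop at $E$, then $\rho(\gamma_E)$ has finite order.
\end{lemma}

\begin{proof}
(i) In a Galois cover, the number of components above $E$ is the index of the image of $H_E$ in the Galois group. We produce large indices by Malcev's argument. View $G$ as a group of matrices, and let $\Gamma$ be the image of $\rho$ and $C$ the closure of $\rho(H_E)$. Then $\Gamma\cap C$ has infinite index in $\Gamma$. Take $g_1,\ldots,g_r\in\Gamma$ in distinct cosets. For $i\ne j$ take a polynomial $p_{ij}$ in the matrix entries which vanishes on $C$ but not at $g_i^{-1}g_j$.

The entries of $\Gamma$, the coefficients of the $p_{ij}$, and the inverses of the numbers $p_{ij}(g_i^{-1}g_j)$ generate a ring of finite type over $\Z$. Modulo a maximal ideal, $\Gamma$ becomes a finite group in which the $g_i$ lie in distinct cosets of the image of $H_E$. The corresponding cover of $X$ is defined over $\overline\Q$, as every finite \'etale cover is.

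(ii) The element $\rho(\gamma_E)$ commutes with the closure of $\rho(H_E)$, hence with $G^\circ$. So some power of it lies in the finite centre of $G^\circ$.
\end{proof}

We recall three facts on a polarized variation of $\Z$-Hodge structure over a smooth algebraic variety (see \cite{De}, \cite{Sc}).

\smallskip

(H1) The group $G^\circ$ is semisimple.

(H2) The Hodge components of a flat global section are flat (the theorem of the fixed part).

(H3) If the monodromy on a punctured disc is trivial, the variation extends over the disc. Its central fibre is the limit Hodge structure, which is then pure.

\begin{proof}[Proof of Theorem \ref{T.vhs}]
Suppose that the variety $U$ has an infinite $S$-integral set, and apply Lemma \ref{L.dev}. Pull the variation back to $X$. By Lemma \ref{L.drop} and (H1), its monodromy around $E$ has finite order. By (H3), the period map on a small punctured disc transversal to $E$ has a limit at the centre. But as we approach the centre, the image in $U$ leaves every compact set. This contradicts the properness of the period map.
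\end{proof}

\section{Families with mild singular fibres}

In Theorems \ref{T.fam} and \ref{T.hyp} the monodromy around $E$ may well be trivial, so a finer argument is needed. If $\rho$ does not drop, we show that the cohomology which survives in the singular fibre stays a Hodge substructure in the nearby smooth fibres. We then show that this is impossible.

Let $W,W^\circ,E$ be as above. Let $f:\mathcal Y\to W$ be flat and projective of relative dimension $q$, and smooth over $W^\circ$. Let $\mathcal U\subset\mathcal Y$ be Zariski open, and let $\rho$ be the monodromy on $H^q$ of the smooth fibres. Take a small disc with coordinate $t$, meeting $E$ transversally at a general point $t=0$. Write $Y_t$ and $U_t$ for the fibres. Let $\Lambda$ be the image of
$$H^q_c(U_0,\Q)\longrightarrow H^q(Y_0,\Q)\longrightarrow H^q(Y_t,\Q),$$
where the second arrow is the specialization map.

\begin{lemma}\label{L.sub}
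Suppose that $\rho$ does not drop at $E$. After a base change $t\mapsto t^e$, the variation $H^q(Y_t)$ extends over the disc, and $\Lambda$ is a subvariation of Hodge structure over the whole disc.
\end{lemma}

\begin{proof}
The first assertion follows from (H1), Lemma \ref{L.drop}(ii) and (H3).

The sheaf $R^q(f|_{\mathcal U})_!\Q$ is constructible, hence locally constant on a dense Zariski open subset of $E$. As the point $t=0$ moves in that subset, the maps displayed above form a morphism of local systems on $\mathcal T-E$. So $\Lambda$ is stable under $H_E$, and therefore under $G^\circ$.

The map from $H^q_c(U_0)$ to the limit Hodge structure is a morphism of mixed Hodge structures (see \cite{PS}). Hence $\Lambda$ is a Hodge substructure of the pure Hodge structure at $t=0$. In particular the polarization is nondegenerate on $\Lambda$. Let $\mathsf p$ be the orthogonal projector onto $\Lambda$.

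This projector commutes with $G^\circ$. It therefore extends to a flat section of the variation of endomorphisms on the finite cover of $W^\circ$ given by $\rho^{-1}(G^\circ)$. By (H2) its Hodge components are flat. On the disc they extend continuously to $t=0$, where only the component of type $(0,0)$ is nonzero. So $\mathsf p$ has type $(0,0)$ at every $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.fam}]
Suppose that there is an infinite $S$-integral set. Apply Lemma \ref{L.dev} and pull the family back to $\tilde X$. The fibres over $E$ are singular, and $\rho$ does not drop at $E$ by Lemma \ref{L.drop}(i). Apply Lemma \ref{L.sub} with $\mathcal U=\mathcal Y$.

The fibre $Y_0$ has Du Bois singularities \cite{KK}. Consequently $h^q(Y_t,\O)$ is constant on the disc, and specialization is surjective on the graded piece of index $0$ of the Hodge filtration \cite{St}. Thus $\Lambda_\C$ contains $H^{0,q}$ at $t=0$, and by conjugation it contains $H^{q,0}$. As $\Lambda$ is a subvariation, it contains $H^{q,0}(Y_t)$ for all $t$.

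Let $y$ be a singular point of $Y_0$. A class in $\Lambda$ restricts to zero on the Milnor fibre at $y$, because the restriction factors through the cohomology of a contractible neighbourhood of $y$. So every holomorphic $q$-form on $Y_t$, for small $t\ne0$, is exact on that Milnor fibre.

Now take a section $\eta_0$ of the dualizing sheaf of $Y_0$ which does not vanish at $y$. By Serre duality and the constancy of $h^q(Y_t,\O)$, it extends to a family $\eta_t$. The germ of our family at $y$ is induced from a versal deformation $\{g(x,s)=0\}$ along an arc $s=s(t)$. We may write $\eta_t=u(x,t)\,dx/dg$ with $u$ a unit.

We use the theorem of Brieskorn and Greuel \cite[Ch.~8]{Lo}, over the base with coordinates $(s,t)$. It says that the sections of the relative dualizing sheaf, modulo differentials of relative $(q-1)$-forms, make up a free module of finite rank. Its fibre at a point off the discriminant is $H^q$ of the Milnor fibre. Its fibre at the origin maps onto the algebra $\O/(g,\partial g/\partial x_i)$ of the singularity, and there $u\,dx/dg$ maps to a unit. So $u\,dx/dg$ is part of a basis of the module. Hence $\eta_t$ is not exact on the Milnor fibre for small $t\ne0$, a contradiction.
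\end{proof}

\section{Hypersurfaces with good reduction}

For a form $F$ put $Y_F=\{F(x_1,\ldots,x_m)=x_0^d\}\subset\P^m$. It has dimension $q=m-1$ and contains $M_F$ as the open set $x_0\ne0$. For a family of smooth forms $F$, let $\rho$ denote the monodromy on $H^{m-1}(Y_F)$ if $d\nmid m$. If $d\mid m$, let it denote the monodromy on $H^m(Y_{F+x_{m+1}^d})$.

\begin{proposition}\label{P.drop}
Let $w\mapsto F_w$ be a morphism from $W$ to $V-\{0\}$, with $F_w$ smooth for $w\in W^\circ$. If $F_w$ is singular and not periodless at a general point of $E$, then $\rho$ drops at $E$.
\end{proposition}

No assumption is made on the dimension of the singular locus, and the limiting hypersurface may be nonreduced. The proof is in five steps.

\medskip

S1. {\it Reduction to $d\nmid m$.} Let $\gamma$ be a cycle in $M_F$ with $\int_\gamma\omega\ne0$, and let $K$ be the real cone over $\gamma$. Then
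$$\int_Ke^{-F}dx=\Gamma(m/d)\int_\gamma\omega\ne0.$$
In the line with coordinate $x_{m+1}$, let $K'$ be the difference of the rays through $1$ and through $e^{2\pi i/d}$. The integral of $e^{-x_{m+1}^d}$ over $K'$ is nonzero, and $K\times K'$ is the cone over a cycle in $M_{F+x_{m+1}^d}$. By Fubini's theorem, $F+x_{m+1}^d$ is not periodless. It is singular exactly when $F$ is. So from now on we may assume $d\nmid m$.

\medskip

S2. {\it The cohomology of $Y_F$ for smooth $F$.} The group $\mu_d$ acts on $Y_F$ by $x_i\mapsto\zeta x_i$ ($i\ge1$), and it fixes $Y_F-M_F$ pointwise. Let $H\subset H^q(Y_F,\C)$ be the sum of the eigenspaces with nontrivial character. It consists of primitive classes, and restriction identifies it with the corresponding part of $H^q(M_F,\C)$. If $R$ is homogeneous of degree $a$ and $d\nmid a+m$, then $R\omega$ defines a class in $H$, with character $\zeta^{a+m}$.

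Put $\sigma=m(d-2)$. For $R$ of degree $\sigma$, let $\Res_F(R)$ be the Grothendieck residue at the origin of $R\,dx/(\partial_1F\cdots\partial_mF)$. We need two facts.

\smallskip

(G1) In the eigenspace containing $\omega$, the smallest nonzero step of the Hodge filtration is the line $\C\omega$.

(G2) For $R$ of degree $\sigma$, the cup product satisfies $\langle\omega,R\omega\rangle=\kappa\,\Res_F(R)$, with a constant $\kappa\ne0$ depending only on $m$ and $d$.

\smallskip

These are the theorems of Griffiths \cite{Gr} and Carlson--Griffiths \cite{CG}, applied to $F-x_0^d$. Indeed, by \cite{Gr} the primitive part of $H^{q-s,s}(Y_F)$ is the component of degree $(s+1)d-m-1$ of the Jacobian algebra of $F-x_0^d$. That algebra is spanned by the products $Rx_0^j$ with $0\le j\le d-2$. The class attached to $Rx_0^j$ restricts on $M_F$ to the residue of $R\,dx/(F-1)^{s+1}$. By homogeneity this equals $\binom{(a+m)/d-1}{s}R\omega$, and the coefficient is nonzero.

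In the eigenspace of $\omega$ we have $d\mid a$, and the least $s$ occurs only for $a=0$. This gives (G1). By \cite{CG}, the cup product of classes of complementary types is a nonzero constant times the residue of the product. Here the product is $Rx_0^{d-2}$, which gives (G2).

\medskip

S3. {\it The class of $\omega$ lies in $\Lambda$.} Suppose that $\rho$ does not drop. Apply Lemma \ref{L.sub} to the family $Y_{F_w}$, with $\mathcal U=\{x_0\ne0\}$. Write $F_t$ for the forms along the disc.

The family $M_{F_t}$ is smooth, also at $t=0$. So each compact $q$-cycle $\gamma$ in $M_{F_0}$ moves to a cycle $\gamma_t$ in $M_{F_t}$, and the periods $\int_{\gamma_t}R\omega$ are holomorphic at $t=0$. By Poincar\'e duality on $M_{F_0}$, the space $\Lambda$ is spanned by the classes of the $\gamma_t$. In particular it is stable under $\mu_d$.

The projector $\mathsf p$ thus commutes with $\mu_d$ and preserves the Hodge filtration. By (G1), for each $t\ne0$ either $\mathsf p\omega=0$ or $\mathsf p\omega=\omega$. Since $F_0$ is not periodless, some period $\int_{\gamma_t}\omega$ is nonzero for all small $t$. So $\omega$ is not orthogonal to $\Lambda$, and therefore $\omega\in\Lambda_\C$ for all small $t\ne0$.

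\medskip

S4. {\it The residues are bounded.} The cup product is nondegenerate on $\Lambda_\C\cap H$. Choose a basis $\gamma_{1,t},\ldots,\gamma_{b,t}$ of this space, made of complex combinations of the cycles in S3. Let $(c_{ij})$ be the inverse of its intersection matrix, which does not depend on $t$. Since $\omega$ lies in this space, we have, up to a sign convention,
$$\langle\omega,R\omega\rangle=\sum_{i,j}c_{ij}\int_{\gamma_{i,t}}\omega\ \int_{\gamma_{j,t}}R\omega .$$
The right side is bounded as $t\to0$. By (G2), the linear forms $\Res_{F_t}$ on the space of polynomials of degree $\sigma$ remain bounded as $t\to0$.

\medskip

S5. {\it The residues are not bounded.} Choose coordinates so that $F_0$ is singular at $(0:\cdots:0:1)$. Write $\partial_iF_t=\sum_ja_{ij}x_j$, where the $a_{ij}$ are forms of degree $d-2$, holomorphic in $t$, and
$$a_{im}=\partial_iF_t(0,\ldots,0,1)\,x_m^{d-2}.$$
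The last column of $(a_{ij})$ vanishes at $t=0$. So the polynomial $\det(a_{ij})$, of degree $\sigma$, tends to $0$ with $t$. On the other hand, the transformation law for residues gives $\Res_{F_t}(\det(a_{ij}))=1$ for all $t\ne0$. This contradicts S4 and proves the proposition. \qed

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{T.hyp}(a)]
Suppose that there is an infinite $S$-integral set, and apply Lemma \ref{L.dev} with $\overline U=B$. Let $W$ be the complement of the zero section in the pull-back of $\O(-1)$ to $\tilde X$. It carries a family of forms. Let $W^\circ$ and $E'$ be the preimages of $X$ and $E$. By Proposition \ref{P.drop}, $\rho$ drops at $E'$.

The kernel of the surjection $\pi_1(W^\circ)\to\pi_1(X)$ is generated by the loop in a fibre, which is central. It acts on cohomology through multiplication of $x_1,\ldots,x_m$ by a $d$-th root of unity, so its image has finite order. Dividing $G$ by this finite central subgroup, we get a representation of $\pi_1(X)$. It drops at $E$, since $H_{E'}$ maps onto $H_E$. By Lemma \ref{L.drop}(i), $E$ is splittable, a contradiction.
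\end{proof}

\begin{proof}[Proof of Theorem \ref{T.hyp}(b)]
Let $V^\circ\subset V^{ss}\subset V$ be the sets of smooth and of semistable forms. Then $V^{ss}\to\overline\M$ is a good quotient by $GL_m$. Over the affine open set $\M=\{\Delta\ne0\}$, its fibres are the orbits in $V^\circ$, and these have finite stabilizers \cite{MFK}.

We first add a level structure, as in \cite{JL}. Let $V'\to V^\circ$ be the finite \'etale cover parametrizing bases of $H^{m-1}(M_F,\Z/3)$. The group $GL_m$ acts on it. The lattice $H^{m-1}(M_F,\Z)$ is free. As a representation of the stabilizer of $F$, its complexification is the Jacobian algebra of $F$ twisted by the determinant. Looking at degrees $0$ and $1$, we see that this representation is faithful. By Minkowski's lemma it remains faithful modulo $3$.

So $GL_m$ acts freely on the affine variety $V'$. Hence $V'$ is a principal bundle over an affine variety $\M'$, which is finite over $\M$. The local system defining $\rho$ is $GL_m$-equivariant, so it descends to $\M'$.

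Suppose that the classes of the $F_j$ have no point of accumulation in $\N$ at any $v\in S$. After discarding finitely many of them, they lie for each $v\in S$ in a compact subset of $\overline\M(k_v)$ disjoint from $\N$. By Chevalley--Weil the $F_j$ lift to points of $V'$ over one number field. Their images form an infinite $S$-integral subset of $\M'$.

Apply Lemma \ref{L.dev} with $U=\M'$, and with $\overline U$ the normalization of $\overline\M$ in $\M'$. We obtain $\phi:\tilde X\to\overline\M$ with $X=\phi^{-1}(\M)$, and a component $E$. If $\phi(E)$ were contained in $\N$, our points would stay in compact sets disjoint from $E$ at the places above $S$. This contradicts Lemma \ref{L.dev}(ii). So $\phi(E)\not\subset\N$.

Put $W^\circ=X\times_{\M'}V'$, a principal $GL_m$-bundle over $X$. Its map to $X\times_\M V^\circ$ is finite. Take the closure of the image in $\tilde X\times_{\overline\M}V^{ss}$, and let $W$ be the normalization of this closure in the function field of $W^\circ$. The part of $W$ above $X$ is $W^\circ$. The closure is $GL_m$-invariant, and a good quotient maps closed invariant sets to closed sets. Hence $W\to\tilde X$ is surjective, and some irreducible divisor $E'\subset W$ dominates $E$.

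Remove the singular locus of $W$, which has codimension $\ge2$. At a general point of $E'$ the form is semistable and singular, and its class is not in $\N$. So it is not periodless, and $\rho$ drops at $E'$ by Proposition \ref{P.drop}.

The map $\pi_1(W^\circ)\to\pi_1(X)$ is surjective, and it sends $H_{E'}$ onto a subgroup of finite index in $H_E$. Indeed, the meridian goes to a positive power of the meridian, and a dominant morphism of smooth varieties has image of finite index on fundamental groups. So $\rho$ drops at $E$. Then $E$ is splittable, a contradiction.
\end{proof}

\subsection{Discussion about the periodless forms}

We first prove the criterion used in the Introduction.

\begin{proposition}\label{P.lct}
If the log canonical threshold of $\{F=0\}\subset\P^{m-1}$ is at least $m/d$, then $F$ is not periodless. This holds in particular if every point has multiplicity at most $d/m$.
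\end{proposition}

\begin{proof}
Let $\Omega$ be the contraction of $dx_1\cdots dx_m$ with the Euler field. Then $\Omega^{\otimes d}/F^m$ is a rational $d$-canonical form on $\P^{m-1}$. The hypothesis says that it has logarithmic poles on a log resolution. Its pull-back to the \'etale cover $M_F$ of $\{F\ne0\}$ is a nonzero constant times $\omega^{\otimes d}$. So $\omega$ has logarithmic poles on a normal crossing compactification of $M_F$. A nonzero logarithmic form is not exact \cite{De}. The last assertion holds because the threshold at a point is at least the inverse of the multiplicity.
\end{proof}

Theorem \ref{T.hyp}(b) gives the full Shafarevich conjecture for each pair $(m,d)$ for which $\N$ is empty. This does not always happen, which is a real limitation of the argument.

\begin{proposition}
Let $Q=yz-x^2$, and let $C=zQ^2-2xy^2Q+y^5$ be Yoshihara's quintic. The septic $QC$ is semistable and periodless.
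\end{proposition}

\begin{proof}
Put $u=xQ-y^3$. Then $yC=Q^3+u^2$. On the surface $QC=1$ we therefore have
$$y=Q(Q^3+u^2),\qquad x=(u+y^3)/Q,\qquad z=(Q^{-1}-y^5+2xy^2Q)/Q^2 .$$
These formulae show that $(Q,u)$ is an isomorphism of the surface onto $\G_m\times\A^1$. So its $H^2$ vanishes, and $QC$ is periodless.

By the Hilbert--Mumford criterion, an unstable quintic has a triple point or contains a line. The derivatives $C_{zz}$, $C_{xz}$, $C_{yy}$ have no common zero in $\P^2$, so $C$ has no triple point. The curve $C=0$ meets the conic $Q=0$ only at $(0:0:1)$. A line in it would thus be the tangent $y=0$, whereas $C(x,0,z)=x^4z$. So $C$ is semistable, as is $Q$. Hilbert--Mumford weights add under products, so $QC$ is semistable.
\end{proof}

NOTE: For plane curves the conjecture follows from Faltings' theorem, so the example is an obstruction only to our way of finding splittable components. We do not know whether, in general, the components of $D$ lying over $\N$ are splittable for some other reason. If they always are, then the proof of Theorem \ref{T.hyp}(b) gives the Shafarevich conjecture for all smooth hypersurfaces.

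\end{document}
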